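# Secret Key from Navigation Satellites down to the Entanglement-Breaking Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Satellites in navigation orbits remain visible for hours, but their downlinks are so lossy that background light decides whether quantum key distribution is possible. Calderaro *et al.* detected single photons from 20000 km and set a signal-to-noise ratio of 100 as the design target for such a link. Here we determine the exact requirement for a positive key rate. Laser pulses, threshold detectors and classical post-processing give a key secure against general attacks whenever the signal-to-noise ratio of one transmitted photon exceeds 1/2. At or below this value a thermal-loss link gives no key under any protocol. Our method never discloses the bases of the key rounds. It also raises the error tolerance of six-state measurements from 27.64%, recently proved optimal for sifted data, to 1/3, and it takes coherent states with heterodyne detection to the entanglement-breaking limit. The results are theoretical. The guaranteed rates are explicit, but far too small for operational use.

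## I. Introduction

Global Navigation Satellite Systems (GNSS) supply position and time to much of the world's infrastructure, and their links need protection. Quantum key distribution (QKD) already operates from low orbits [1], and its finite-key performance has been modelled up to geostationary altitude [2]. Calderaro *et al.* [3] reached GNSS distances by detecting photons reflected from GLONASS satellites. They measured a signal-to-noise ratio (SNR) near 0.5 with about 15 photons per pulse leaving the satellite. They then estimated how an active source of about one photon per pulse could reach an SNR of 100. How much SNR a key actually requires was left open.

An entanglement-breaking channel gives no key [4]. Mele, Lami and Giovannetti proved that every other single-mode Gaussian channel does give key [5], but their protocols distribute and distill entanglement. With classical post-processing, the known tolerances are lower. Two-way communication [6] tolerates error rates of 20% for BB84 and $(5-\sqrt5)/10\approx27.64\%$ for the six-state protocol [7], whereas entanglement survives up to 25% and 1/3. Three recent works proved that these classical thresholds are exact [8–10]. Shi *et al.* [10] also showed that quantum processing at one end does not help, and reached 1/3 with two-qubit gates at both ends. Advantage distillation has been adapted to laser pulses [11] and to Gaussian states [12]. To our knowledge, classical post-processing has been shown to reach the entanglement limit only for restricted eavesdroppers [12,13].

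Here we reach that limit against general attacks, using a laser, a polarization analyser and classical processing. This does not contradict [8–10], where the basis of each key round is fixed or announced. We replace sifting with a random acceptance rule that keeps the bases private.

Several ingredients come from earlier work. Our criterion has the form of the Hillery–Zubairy entanglement inequality [14]. The parity checks are those of [6,15], and the reference pulses act as decoys [16]. Private noise is treated as a shield system [17], and phase errors are estimated from linear combinations of observed frequencies [18]. Our first step plays the part of the quantum parity checks that precede advantage distillation in [10,19]. The new element is a way to obtain their effect after all signals have been measured.

## II. The optical setup

The satellite (Alice) emits coherent pulses with a uniformly random, undisclosed global phase. Each pulse is of one of two equally likely types:

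- A *signal* has amplitudes $(\sqrt\mu,\sqrt\nu e^{i\varphi})$ in the $H$ and $V$ polarizations, with $\varphi$ uniform.
- A *reference* has amplitudes $(\sqrt\mu,0)$.

The ground station (Bob) chooses uniformly among the bases $\{H,V\}$, $\{e_0,e_2\}$ and $\{e_1,e_3\}$, where $e_d=(H+i^dV)/\sqrt2$. He uses two threshold detectors of equal efficiency and announces only whether there was a click. Losses and dark counts are attributed to the channel, which the eavesdropper (Eve) controls. The devices are otherwise assumed to behave as described, and the public channel is authenticated.

Each party attaches three numbers to every outcome.

**Definition.** A *score* for a measurement $A(dx)$ is a triple of functions $(s,t,l)$, with $0\le s\le1$, $t$ complex, $l$ real and $|t|,|l|\le1$, such that the operators $S=\int s\,dA$, $T=\int t\,dA$ and $L=\int l\,dA$ satisfy

$$\begin{pmatrix}S&T\\T^\dagger&L\end{pmatrix}\ge0.\tag{1}$$

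**Alice's score.** She assigns $(1,e^{-i\varphi},1)$ to a signal and $(0,0,-e^{-\nu})$ to a reference.

To check (1), we describe her preparation as a measurement. Let $p^\mu_k$ be the Poisson weights, let $|k,j\rangle$ contain $k$ photons in $H$ and $j$ in $V$, and let $[\cdot]$ denote an indicator. Her pulses are obtained by measuring the first half of

$$\sum_{k,j}\sqrt{p^\mu_k\,(p^\nu_j+[j=0])/2}\;|k,j\rangle|k,j\rangle$$

with the operators

$$\langle k,j|A(d\varphi)|k',j'\rangle=[k+j=k'+j']\,g_jg_{j'}e^{i(j'-j)\varphi}\frac{d\varphi}{2\pi},\qquad A_{\rm ref}=\frac{\Pi_0}{1+e^{-\nu}}.$$

Here $\Pi_0$ projects on $j=0$, $g_0^2=e^{-\nu}/(1+e^{-\nu})$, and $g_j=1$ for $j\ge1$. Put $E=\sum_{k\ge1,\,j\ge0}|k,j\rangle\langle k-1,j+1|$. Integration gives

$$S=\sum_{k,j} g_j^2|k,j\rangle\langle k,j|,\qquad T=S^{1/2}E,\qquad L=1-\Pi_0=E^\dagger E.$$

The matrix in (1) is therefore the Gram matrix of $S^{1/2}$ and $E$, and is positive.

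**Bob's score.** He assigns $(1,0,0)$ when only $H$ clicks, $(0,0,1)$ when only $V$ clicks, $(0,i^d/2,0)$ when only $e_d$ clicks, and $(1,0,1)$ to any double click.

The three operators conserve the photon number $k$. For $k=1$ they are $|H\rangle\langle H|/3$, $|H\rangle\langle V|/3$ and $|V\rangle\langle V|/3$, so (1) holds.

For $k\ge2$, let $M_e$ project on all photons having polarization $e$. Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the photon-number differences in the three bases. Then $\Sigma_i^2\ge k^2(M_e+M_{e^\perp})$ for the corresponding basis, and $\sum_i\Sigma_i^2\le k(k+2)$ because the total spin is at most $k/2$. The six projectors $M_e$ thus sum to at most $1+2/k\le2$, so the three double-click projectors sum to at least 1. It follows that $S,L\ge1/3$. Since $\|T\|\le1/3$, (1) holds again. The argument allows any number of spatial and temporal modes.

## III. Model of the channel losses and noise

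The channel model describes the link in the absence of an attack. It is used to predict acceptance and the rate, but not to prove secrecy.

Let $\eta$ be the overall transmittance, and $n$ the mean number of unpolarized background counts per gate and per polarization. The single-photon SNR is

$$\mathrm{SNR}_1=\frac{\eta}{2n}.$$

Suppose the emitted pulse has mean photon number $I$ in the polarization seen by one detector. That detector clicks with probability

$$\Gamma(I)=1-\frac{e^{-\eta I/(1+n)}}{1+n}\qquad\text{or}\qquad\Gamma(I)=1-e^{-\eta I-n},$$

for a thermal-loss channel or a multimode Poisson background, respectively. The two detectors click independently. With $y=\eta I+n$, both models give $1-y\le1-\Gamma\le1/(1+y)$, and hence

$$y-y^2\le\Gamma(I)\le y.\tag{2}$$

The protocol depends on three averages over the rounds with a click:

$$c=\mathbb E[t_At_B],\qquad u=\mathbb E[l_As_B],\qquad v=\mathbb E[s_Al_B].\tag{3}$$

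For $n<\eta$ we set

$$r=\frac n\eta,\qquad\delta=1-r,\qquad\mu=\frac{(2-\delta)^2}{\delta},\qquad\nu=\frac\delta4.\tag{4}$$

These values satisfy

$$\sqrt{\mu\nu}=1-\frac\delta2,\qquad\nu(\mu+r)=\nu+r=1-\frac{3\delta}4.$$

The values of $y$ at the two detectors sum to at most $Y=\eta(\mu+\nu+2r)\le4\eta/\delta$. The click probability $P_{\rm cl}$ is therefore at most $Y$, and a double click in a given basis has probability at most $Y^2/4$.

A signal has intensity $I_d=(\mu+\nu)/2+\sqrt{\mu\nu}\cos(\varphi-d\pi/2)$ in polarization $e_d$, so $\frac12\sum_di^dI_d=\sqrt{\mu\nu}\,e^{i\varphi}$. Double clicks cancel in the difference between the two detectors of a basis. Using (2),

$$6P_{\rm cl}|c|=\Big|\int\frac{d\varphi}{2\pi}\,\frac{e^{-i\varphi}}2\sum_di^d\,\Gamma(I_d)\Big|\ge\eta\sqrt{\mu\nu}-Y^2.$$

In the basis $\{H,V\}$, $s_B=1$ exactly when the $H$ detector clicks, which has probability $\Gamma(\mu)$ for both types of pulse. Likewise $l_B=1$ exactly when the $V$ detector clicks. Adding the double clicks in the other two bases gives

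$$6P_{\rm cl}\,u\le(1-e^{-\nu})\Gamma(\mu)+\frac{Y^2}2\le\eta\nu(\mu+r)+\frac{Y^2}2,\qquad 6P_{\rm cl}\,v\le\eta(\nu+r)+\frac{Y^2}2.$$

If $\eta\le\delta^3/256$, then $Y^2\le\eta\delta/16$. Hence $6P_{\rm cl}|c|\ge\eta(1-9\delta/16)$ and $6P_{\rm cl}\max(u,v)\le\eta(1-23\delta/32)$, which imply

$$\max(u,v)\le\Big(1-\frac{5\delta}{32}\Big)|c|,\qquad P_{\rm cl}|c|\ge\frac{7\eta}{96},\qquad|c|\ge\frac\delta{55}.\tag{5}$$

## IV. Secret key from unsifted detections

A key rate is *achievable* if the correctness and trace-distance secrecy errors tend to zero for all attacks, and the abort probability tends to zero on the honest link.

**Theorem 1.** Let $\mathrm{SNR}_1>1/2$, define $\delta,\mu,\nu$ by (4), and let $N=\lceil32/\delta\rceil$. If $\eta\le\delta^3/256$, the setup of Sec. II achieves

$$K\ge\frac{10^{-13}}N\Big(\frac\delta{55}\Big)^{6N}\eta\tag{6}$$

bits per pulse with classical post-processing. For the thermal-loss channel of any transmittance, this setup, with a receiver attenuator if needed, achieves a positive rate if $\mathrm{SNR}_1>1/2$. No protocol does so if $\mathrm{SNR}_1\le1/2$.

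We derive this from a general criterion.

**Theorem 2.** Suppose Alice and Bob apply fixed local measurements, equipped with scores, in each round. Let the honest rounds be independent copies of a state whose averages (3) satisfy

$$|c|^2>uv.\tag{7}$$

Then classical post-processing achieves a positive key rate, even though Eve may distribute any joint state of all rounds. If $\max(u,v)\le\kappa|c|$ and $\kappa^N\le1/128$ for a positive integer $N$, it achieves at least $10^{-13}|c|^{6N}/N$ bits per round.

The first claim follows from the second. By (1), $u,v\ge0$. If $v\ge|c|$, choose $\lambda$ with $u/|c|<\lambda<|c|/v$, and replace Alice's score with $(\lambda^2s,\lambda t,l)$. This is again a score, and it makes both $u$ and $v$ smaller than $|c|$. The case $u\ge|c|$ is symmetric. Multiplying $t_A$ by a phase, we may also take $c>0$. We set

$$\theta=c^N/400.$$

**Step 1: random acceptance.** The rounds are divided into groups of $N$. For each group, each party multiplies its $N$ scores componentwise. We write $(s,t,l)$ for the product and $S,T,L$ for its operators. These still satisfy (1), because an entrywise tensor product of positive block matrices is a compression of their full tensor product.

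A public phase $\omega$ is drawn uniformly from $\{1,i,-1,-i\}$. Alice outputs the bit $a=\pm1$ with probability $w_a/4$, where

$$w_a=s+\theta^2l+3\theta+2a\theta\,\mathrm{Re}(\omega t).\tag{8}$$

Otherwise she fails. The bounds on the score give $w_\pm\ge0$ and $w_++w_-<4$. Bob does the same with $\bar\omega$, obtaining $b$. They announce only success or failure, and keep the group if both succeed.

The analysis uses one further function,

$$\chi=s-\theta^2l+3\theta-2i\theta\,\mathrm{Im}(\omega t),$$

again with $\bar\omega$ for Bob. Let $W_\pm$ and $C$ be the operators obtained by integrating $w_\pm$ and $\chi$ against the measurement. Direct multiplication gives

$$\begin{pmatrix}W_+&C\\C^\dagger&W_-\end{pmatrix}=V^\dagger\begin{pmatrix}S&T\\T^\dagger&L\end{pmatrix}V+3\theta\begin{pmatrix}1&1\\1&1\end{pmatrix}\ge0,\qquad V=\begin{pmatrix}1&1\\\theta\omega&-\theta\omega\end{pmatrix}.\tag{9}$$

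This identity is the central point. The first term describes a coherent filter on $N$ signals, which individual measurements cannot generally implement. Adding the second term makes the weights (8) nonnegative, so that they can be applied to classical data. That term is equally large on and off the diagonal, so it introduces no phase errors of its own.

We now average over the honest data and over $\omega$. Terms containing $\omega^{\pm1}$ or $\omega^{\pm2}$ vanish, leaving

$$\mathbb E[w^A_aw^B_b]=P(1+ab\gamma),\qquad\mathbb E[\chi^A\chi^B]=P(1-\zeta+\gamma),\qquad\mathbb E[\chi^A\bar\chi^B]=P(1-\zeta-\gamma).\tag{10}$$

The constants are defined by

$$P=\mathbb E\big[(s_A+\theta^2l_A+3\theta)(s_B+\theta^2l_B+3\theta)\big],\qquad P\gamma=2\theta^2c^N,$$

$$P\zeta=2\theta^2\big(u^N+v^N+3\theta\,\mathbb E[l_A]+3\theta\,\mathbb E[l_B]\big),$$

where the scores are those of a whole group. Since $S,L\ge0$, we have $9\theta^2\le P\le1.02$ and $\zeta\ge0$. Consequently

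$$0<\gamma\le\frac29,\qquad\frac\zeta\gamma\le\frac2{128}+\frac6{400}<\frac1{32}.\tag{11}$$

**Step 2: parity checks.** Let $m$ be the power of two with $1\le m\gamma<2$. A *frame* consists of $G=\lfloor10/(\theta^4c^{2N})\rfloor$ groups, processed in order.

Each kept group supplies a bit of level 0. Whenever two bits of the same level are available, each party announces the product of its own two bits. If the announcements agree, the first bit moves up one level and the second is dropped. Otherwise both are dropped. The frame succeeds as soon as a bit reaches level $\log_2m$, and fails if its groups run out first.

On the honest link a group is kept with probability $P/4$. A parity check between independent bits with a common error rate $e$ passes with probability $e^2+(1-e)^2\ge1/2$. Each level therefore multiplies the expected cost by at most four. With an unlimited supply, the expected number of groups needed would be at most

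$$\frac{4m^2}P<\frac{4P}{\theta^4c^{2N}}<\frac G2.$$

By Markov's inequality, a frame succeeds with probability $p_f\ge1/2$.

**Step 3: testing and hashing.** Before Steps 1 and 2 are run, a small random fraction of the frames is selected for testing. Only these frames have their raw data disclosed. The output bits of the remaining frames undergo error correction and privacy amplification.

The Supplementary Material specifies the test and proves that this step extracts $1-h(0.041)-h(0.12)>1/5$ secret bits per output bit, asymptotically. Here $h$ is the binary entropy. As the tested fraction tends to zero, the rate per round becomes at least

$$\frac1{10NG}\ge\frac{\theta^4c^{2N}}{100N}=\frac{c^{6N}}{2.56\times10^{12}\,N}.$$

This proves Theorem 2. ∎

**Proof of Theorem 1.** Bob's measurement commutes with the vacuum projector. Announcing the clicks is therefore equivalent to measuring that projector first. The rounds with a click are left in some joint state, and Theorem 2 allows any such state. The parties use a fixed number of these rounds, and abort if there are too few.

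By (5) we may take $\kappa=1-5\delta/32$, for which $\kappa^N\le e^{-5}<1/128$. The rate per pulse is at least $10^{-13}P_{\rm cl}|c|^{6N}/N$, and the last two bounds in (5) give (6).

If a thermal-loss channel has $\eta>\delta^3/256$, Bob attenuates the incoming light. This multiplies $\eta$ and $n$ by the same factor and leaves $\delta$ unchanged.

The converse is standard [4,5]. If $n\ge\eta$, Eve heterodynes each polarization mode with outcome $\beta$. She resends $|\sqrt\eta\,\beta\rangle$ with $n-\eta$ photons of added Gaussian noise. This reproduces the channel exactly, so the channel is entanglement breaking. ∎

Theorem 2 has two further consequences, both proved in the Supplementary Material.

**Corollary 1.** Six-state preparations and measurements give a positive key rate with classical post-processing for every depolarizing error rate $Q<1/3$. More generally, every known entangled two-qubit state gives key from single-qubit measurements and classical post-processing.

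**Corollary 2.** Coherent states, heterodyne detection and classical post-processing give key over a single-mode thermal-loss channel if and only if $n<\eta$. Equivalently, the excess noise $2n/\eta$, referred to the input, must be below two shot-noise units.

## V. Towards key distribution from GNSS

We apply these results to the published Glonass-134 data at 19500 km [3]. The reported losses of 62.1 dB and 11.8 dB give $\eta\approx4.1\times10^{-8}$. A background of about 2.8 kHz in a 400 ps gate gives $2n\approx1.1\times10^{-6}$. Hence $\mathrm{SNR}_1\approx0.037$, in agreement with the reported SNR of 0.53 at 14.5 photons per pulse. We assume a polarization analyser with the same overall efficiency and total background as that receiver.

The table converts each requirement into the improvement needed over the measured link. For single photons at high loss, the error rate is $Q=1/[2(1+\mathrm{SNR}_1)]$.

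| Requirement | Source | Largest $Q$ | Smallest $\mathrm{SNR}_1$ | Improvement needed |
|---|---|---|---|---|
| Design target [3] | about one photon per pulse | 0.5% | 100 | 34.4 dB |
| BB84, one-way processing [20] | single photons | 11.0% | 3.5 | 19.9 dB |
| BB84, best processing of sifted data [7–10] | single photons | 20% | 1.5 | 16.1 dB |
| Six-state, best processing of sifted data [7–10] | single photons | 27.64% | 0.809 | 13.4 dB |
| **This work** | **laser or single photons** | **1/3** | **0.5** | **11.4 dB** |

The exact threshold lies 23 dB below the target of [3]. It also lies 2.1 dB below the optimum for sifted six-state data from an ideal single-photon source. At fixed background and with diffraction-limited loss, the latter gain extends the maximum range by 27%.

The pulses need not be weak. At $\mathrm{SNR}_1=0.625$, where no processing of sifted single-photon six-state data yields a key, Eq. (4) prescribes $\mu=16.2$ and $\nu=0.05$. This is close to the brightness of the reflected pulses in [3]. The link would have $\eta\approx7\times10^{-7}$, well below $\delta^3/256\approx3\times10^{-5}$, so no attenuator is needed.

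These comparisons concern the existence of a key. The target of [3] was chosen for useful throughput, which we do not provide near the threshold. At fixed SNR the bound (6) is linear in $\eta$, the best possible scaling without repeaters [21]. Its coefficient is unoptimized, however, and far too small to give a key during a satellite pass.

## VI. Conclusions

We have shown that a laser in orbit and a photon-counting ground station can distill a secret key whenever the single-photon SNR exceeds 1/2. For a thermal-loss link, no source, receiver or quantum processor can lower this threshold. The same construction removes the gap between classical post-processing and entanglement for six-state measurements and for coherent-state protocols. The gap established in [8–10] for the six-state protocol is thus a cost of making the bases public.

Two questions remain open. One is whether private bases can give useful rates beyond the sifted thresholds. The other is the exact threshold for unsifted BB84 data, since our qubit scores use all three bases.

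## Supplementary Material

**Security against general attacks.** We complete the proof of Theorem 2 by specifying and analysing Step 3.

*Virtual qubits.* Let $x,y$ be the raw data of a frame, and let $\tau$ be a successful public transcript, including the phases $\omega$. The transcript identifies the set $\mathcal I$ of $m$ groups that were merged into the output bit. The parities announced within $\mathcal I$ fix each of these bits relative to the output, as $a_i=\sigma_ia$ and $b_i=\sigma_ib$. The signs $\sigma_i$ are common to both parties because their announcements agreed. No announcement links $\mathcal I$ to another group.

The probability of $(\tau,a,b)$ given $(x,y)$ is therefore $4^{-G}f^A_{\tau,a}(x)f^B_{\tau,b}(y)$, where

$$f_{\tau,a}=g_\tau\prod_{i\in\mathcal I}\frac{w_{\sigma_ia}(x_i)}4.$$

The factor $g_\tau\ge0$ depends only on the data and phases outside $\mathcal I$. Define also

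$$\psi_\tau=g_\tau\prod_{i\in\mathcal I}\frac{\chi_{\sigma_i}(x_i)}4,\qquad\chi_+=\chi,\quad\chi_-=\bar\chi.$$

Let $F_{\tau,\pm}$ and $\Psi_\tau$ be the operators of $f_{\tau,\pm}$ and $\psi_\tau$. Taking entrywise tensor products of (9) gives

$$\begin{pmatrix}F_{\tau,+}&\Psi_\tau\\\Psi_\tau^\dagger&F_{\tau,-}\end{pmatrix}\ge0.$$

Hence there are operators $J_{\tau,\pm}$ with $J_{\tau,a}^\dagger J_{\tau,a}=F_{\tau,a}$ and $J_{\tau,+}^\dagger J_{\tau,-}=\Psi_\tau$. The map $J_\tau=\sum_a|a\rangle\otimes J_{\tau,a}$ produces a qubit, with $Z$ basis $|a\rangle$, and a private auxiliary system.

Consider the instrument with Kraus operators $2^{-G}J^A_\tau\otimes J^B_\tau$ for successful transcripts. For each unsuccessful transcript, use the square root of its measurement operator. Measuring both qubits in $Z$ gives the same measurement operators for $(\tau,a,b)$ as the real protocol. It therefore gives the same joint state with Eve.

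Call it a *phase error* if the frame succeeds and $X$ measurements on the two qubits disagree. Since $J_\tau^\dagger(X\otimes1)J_\tau=\Psi_\tau+\Psi_\tau^\dagger$, the measurement operator of this event is $\int z(x,y)\,A(dx)\otimes B(dy)$, where

$$z=\frac{4^{-G}}2\sum_\tau\Big[(f^A_{\tau,+}+f^A_{\tau,-})(f^B_{\tau,+}+f^B_{\tau,-})-4\,\mathrm{Re}\,\psi^A_\tau\;\mathrm{Re}\,\psi^B_\tau\Big].\tag{12}$$

The sum runs over the finitely many successful transcripts. Thus $z$ is a known bounded function of the raw data. For every state of the frame, its mean equals the phase-error probability.

*Honest error rates.* Fix the transcript except for the phases in $\mathcal I$, and average over those phases using (10). Up to a common factor, the outputs $(a,b)$ have weight $(1+ab\gamma)^m$. With the same factor, the last product in (12) averages to $2[(1-\zeta+\gamma)^m+(1-\zeta-\gamma)^m]$. Given success, the bit and phase error rates are therefore

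$$e_Z=\frac{(1-\gamma)^m}{(1+\gamma)^m+(1-\gamma)^m},\qquad1-2e_X=\frac{(1-\zeta+\gamma)^m+(1-\zeta-\gamma)^m}{(1+\gamma)^m+(1-\gamma)^m}.$$

Since $(1+\gamma)/(1-\gamma)\ge e^{2\gamma}$ and $m\gamma\ge1$, we have $e_Z\le1/(1+e^2)<0.12$. Next, $1-\zeta\pm\gamma\ge(1\pm\gamma)[1-\zeta/(1-\gamma)]$. Bernoulli's inequality, (11) and $m\gamma<2$ then give

$$e_X\le\frac{m\zeta}{2(1-\gamma)}\le\frac9{224}<0.041.$$

*The test.* After all transmissions, each of $M$ frames is independently selected for testing with probability $q$. Fix a small $\Delta>0$ and put $n_K=\lfloor M(1-q)(p_f-\Delta)\rfloor$. The parties abort unless at least $n_K$ untested frames succeed and

$$(1-q)\Big(\frac1q\sum_{\rm tested}z+M\Delta\Big)\le0.041\,n_K.\tag{13}$$

They retain the first $n_K$ output bits. On the honest link $\mathbb E[z]=p_fe_X$, so for small $\Delta$ the abort probability tends to zero.

Now let Eve distribute any state, and imagine measuring all virtual qubits in $X$. Measurements on different frames commute, so they can be performed in sequence. For frame $i$, let $\xi_i=1/(1-q)$ if it is untested and has a phase error, $\xi_i=-z/q$ if it is tested, and $\xi_i=0$ otherwise.

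The choice to test a frame is independent of its state conditioned on the earlier outcomes. By (12), $\xi_i$ therefore has conditional mean zero. Also $|\xi_i|\le\xi_{\max}:=\max\{1/(1-q),\sup|z|/q\}$. If (13) holds and the retained bits have more than $0.041n_K$ phase errors, then $\sum_i\xi_i>M\Delta$. By the Azuma–Hoeffding inequality, this joint event has probability at most

$$\epsilon^2=\exp\Big(-\frac{M\Delta^2}{2\xi_{\max}^2}\Big).$$

*Privacy amplification.* Let $\rho$ be the subnormalized state of the retained qubits and Eve when the test passes. Eve's system includes all public messages. Let $\Pi$ project on at most $0.041n_K$ phase errors. The gentle measurement lemma gives $\frac12\|\rho-\Pi\rho\Pi\|_1\le\epsilon$.

In $\Pi\rho\Pi$, Bob's $X$ string leaves at most $2^{n_Kh(0.041)}$ possibilities for Alice's. The uncertainty relation $H_{\min}(Z_A|\mathrm{Eve})+H_{\max}(X_A|X_B)\ge n_K$ [22] then gives

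$$H_{\min}(Z_A|\mathrm{Eve})\ge n_K[1-h(0.041)].$$

Alice sends a syndrome and a two-universal verification hash, of total length $\ell_{\rm EC}=n_Kh(0.12)+o(n_K)$. This corrects the honest errors with probability tending to one, and makes the correctness error vanish for all attacks. The message lowers the min-entropy by at most $\ell_{\rm EC}$. Restricting the subnormalized state to successful verification cannot lower it further.

By the leftover hash lemma [23], two-universal hashing to $\ell$ bits has secrecy error at most

$$2\epsilon+\tfrac12\,2^{-\left(n_K[1-h(0.041)]-\ell_{\rm EC}-\ell\right)/2}.$$

This tends to zero for $\ell=n_K[1-h(0.041)-h(0.12)]-o(n_K)$, with a suitable sublinear term. Since $h(0.041)<0.25$ and $h(0.12)<0.53$, Step 3 has the stated yield. ∎

**Proof of Corollary 1.** Each party measures uniformly in three mutually unbiased bases and uses Bob's single-click scores, with $H,V$ replaced by $0,1$. For a two-qubit state $\rho$,

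$$9c=\langle11|\rho|00\rangle,\qquad9u=\langle10|\rho|10\rangle,\qquad9v=\langle01|\rho|01\rangle.$$

The six-state protocol with depolarizing noise corresponds to $\rho=(1-2Q)|\Phi^+\rangle\langle\Phi^+|+(Q/2)\,\mathbb 1$. Then $c=(1-2Q)/18$ and $u=v=Q/18$, so (7) holds for $Q<1/3$.

For a general entangled two-qubit state, the partial transpose has an eigenvector with negative eigenvalue [24]. Choose the local bases from its Schmidt decomposition, conjugating Bob's basis. With suitable labels, the partial transpose compressed to the two Schmidt terms is

$$9\begin{pmatrix}v&\bar c\\c&u\end{pmatrix}.$$

This matrix is not positive semidefinite, while $u,v\ge0$. Hence (7) holds. ∎

**Proof of Corollary 2.** Alice sends the vacuum or $|\sqrt\nu e^{i\varphi}\rangle$ with equal probability, where $\varphi$ is uniform and defined relative to Bob's local oscillator. Her score and the proof of (1) are those of Sec. II with the $H$ mode deleted.

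For Bob's heterodyne outcome $\beta$ and $0<\lambda<1$, put $f=e^{-(1/\lambda-1)|\beta|^2}$ and

$$s=\frac f\lambda,\qquad t=\frac{\beta f}{\lambda^2},\qquad l=\frac{(|\beta|^2-\lambda)f}{\lambda^3}.$$

Let $\hat b$ be the annihilation operator and $\hat n=\hat b^\dagger\hat b$. The identity $\int f\,|\beta\rangle\langle\beta|\,d^2\beta/\pi=\lambda^{\hat n+1}$ gives

$$S=\lambda^{\hat n},\qquad T=\lambda^{\hat n}\hat b,\qquad L=\hat b^\dagger\lambda^{\hat n}\hat b,$$

so (1) holds. The three functions are bounded. Dividing them by a common constant makes them a score and leaves (7) unchanged.

As $\lambda\to0$, the operators converge in norm to $|0\rangle\langle0|$, $|0\rangle\langle1|$ and $|1\rangle\langle1|$. Bob receives displaced thermal states. With $p_0=e^{-\eta\nu/(1+n)}/(1+n)$, their matrix elements give the limits

$$2c=\frac{p_0\sqrt{\eta\nu}}{1+n},\qquad2u=p_0-\frac{e^{-\nu}}{1+n},\qquad2v=p_0\,\frac{n(1+n)+\eta\nu}{(1+n)^2}.$$

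Letting $\nu\to0$ afterwards,

$$\frac{uv}{c^2}\longrightarrow\frac{n(1+n-\eta)}\eta=1-\frac{(\eta-n)(1+n)}\eta.$$

If $n<\eta$, then (7) holds for some positive $\nu$ and $\lambda$, and Theorem 2 gives a key. If $n\ge\eta$, the attack in the proof of Theorem 1 excludes one. ∎
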